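\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\bul}{\bullet}
\newcommand{\G}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{defi}{Definition}
\newtheorem{pred}{Proposition}
\newtheorem{teo}{Theorem}
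\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\Large\bf The Hochschild Cohomology Ring\\[0.3cm]
of a Quantized Symplectic Orbifold}\\[0.6cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let a finite group $G$ act on a symplectic manifold $X$ and on a deformation
quantization $\cA$ of $X$ over $\bbC((\h))$. We determine the cup product on
the Hochschild cohomology of $\cA\rtimes G$. If $X$ is complex analytic or
algebraic, we obtain the Chen-Ruan ring of $[X/G]$. This proves the
multiplicative conjecture of Ginzburg and Kaledin. If $X$ is a real manifold,
we obtain the virtual cohomology ring of $[X/G]$, whose product contains Euler
classes of excess bundles. For compact real manifolds and for affine varieties
we also show that the Gerstenhaber bracket is zero and that deformations are
unobstructed, as conjectured by Dolgushev and Etingof.
\end{abstract}

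\section{Introduction}
Once $\h$ is inverted, the Hochschild cohomology of a quantized symplectic
manifold becomes a topological invariant. Weinstein and Xu \cite{WX} identified
it with De Rham cohomology as a graded vector space. Dolgushev
\cite[Theorem 1]{D} proved that the two are isomorphic as rings and that the
Gerstenhaber bracket is zero.

In this paper we extend Dolgushev's theorem to quotients of symplectic manifolds
by finite groups. For complex symplectic varieties the expected answer was
formulated by Ginzburg and Kaledin \cite[\S 1.2]{GK} (see also
\cite[Conjecture 10.6]{NS}): the Hochschild cohomology ring should be the
orbifold cohomology ring of Chen and Ruan \cite{CR}, \cite{FG}. We prove this
for every finite group and every equivariant quantization, and we find the
corresponding ring for real symplectic manifolds.

The case of a linear action on a vector space is contained in \cite{AFLS} and
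\cite{SA}. The additive isomorphism was established by Dolgushev and Etingof
\cite{DE} for affine varieties, and in \cite{NPPT}, \cite{PPTT} for real
orbifolds. The closest work on the product is that of Pflaum, Posthuma, Tang and
Tseng \cite{PPTT}. In their formula for real orbifolds the sectors of $g$ and
$h$ multiply nontrivially only where the codimensions of their fixed loci add
up to that of $gh$. Our theorem~\ref{real} disagrees with that formula: it
shows that the formula describes an associated graded ring, which need not be
isomorphic to the ring itself. We give an example in section~4. For undeformed
algebraic orbifolds an associated graded ring was computed by Negron and
Schedler \cite{NS}, who also showed that it can differ from the full ring.

Dolgushev and Etingof \cite{DE} further conjectured that deformations of a
quantized symplectic orbifold are unobstructed. This is known for cotangent
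bundles \cite{E}, and in part for $\mathbb Z_2$-orbifolds \cite{HT}. We prove it
by adapting the $T^1$-lifting proof \cite{Kaw} of the Bogomolov-Tian-Todorov
theorem. Related noncommutative versions of that theorem are given in \cite{TV}
and \cite{I}.

Our main difficulty is that the product is not determined by its effect on
cohomology sheaves. It is encoded by classes, usually of positive degree, on the
common fixed loci of pairs of group elements. We show that these are
characteristic classes of the tangent bundle and compute them in universal
examples. This strategy is borrowed from the algebraic index theorems of Fedosov
\cite{F} and Nest and Tsygan \cite{NT}. We use the language of modules over
quantizations developed in \cite{KS}; for the additive structure of
$\RHom$ between modules on general complex Lagrangians see \cite{GS}. The
normalizing factor $\det(1-g)^{1/2}$ which appears below was found, for
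transversal intersections, by Etingof, Negron and Schedler \cite{NS}.

The paper is arranged as follows. Section~2 contains the definitions and the
three theorems. In section~3 we construct and compute the characteristic
classes and prove the theorems. Section~4 gives an example and a corollary.
Appendix A compares the algebraic and analytic settings, and Appendix B
determines a sign.

We write $\bbK=\bbC((\h))$. Dimensions and tangent bundles are real for real
manifolds and complex for complex ones. Cohomology of a space is taken in the
classical topology with coefficients in $\bbK$, and $e(\cdot)$ is the Euler
class. For a representation or a vector bundle $E$ we denote by $E^g$ the fixed
part of $g$.

\section{Hochschild cohomology and orbifold cohomology of a symplectic quotient}
Let $(X,\omega)$ be a real symplectic manifold, a complex manifold with a
holomorphic symplectic form, or a smooth symplectic algebraic variety over
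$\bbC$. Accordingly $\cO_X$ is the sheaf of smooth complex valued, holomorphic,
or regular functions. Let a finite group $G$ act on $X$ preserving $\omega$.

An {\it equivariant quantization} is a $G$-equivariant sheaf $\cA_+$ of
$\bbC[[\h]]$-algebras with $\cA_+/\h\cA_+=\cO_X$ which is locally
$\cO_X[[\h]]$ with a bidifferential star-product satisfying
$a*b-b*a=\h\{a,b\}$ mod $\h^2$. The gluing maps are series of differential
operators, and so are the actions of elements of $G$ after composition with
the inverse of their action on functions. (For varieties these conditions on
operators are automatic \cite{Y}.) We put $\cA=\cA_+[\h^{-1}]$.

The product $*$ in the first variable and the opposite product in the second
define a quantization $\cA^e_+$ of $X\times X$, with localization $\cA^e$. The
summand $\cA g$ of $\cA\rtimes G$ is an $\cA^e$-module supported on
$\{(x,g^{-1}x)\}$. As in \cite{GK}, we define Hochschild cohomology by Ext groups:
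\begin{equation}\label{HH}
HH^{\bul}(\cA,\cA\rtimes G)=\bigoplus_{g\in G}\Ext^{\bul}_{\cA^e}(\cA,\cA g)\,.
\end{equation}
Twisting the right action by $h$ identifies $\Ext(\cA,\cA g)$ with
$\Ext(\cA h,\cA gh)$. The cup product of classes in the summands $g$ and $h$ is
the Yoneda composition $\cA\to\cA h\to\cA gh$. The ring
$HH^{\bul}(\cA\rtimes G)$ is the $G$-invariant part of (\ref{HH}).

Suppose that $X$ is a compact real manifold or an affine variety, and let
$A=\cA(X)$. Then $HH^{\bul}(\cA\rtimes G)$ is the usual ring
$HH^{\bul}(A\rtimes G)$, defined by Laurent series in $\h$ of Hochschild cochains
of $\cO(X)\rtimes G$, which are taken to be continuous in the real case. Indeed,
$\cO(X)$ has a finite, linearly split resolution by finitely generated
projective $\cO(X\times X)$-modules (cf.\ \cite{Co} for the real case). It lifts
order by order in $\h$. The lift is homotopy equivalent to the completed bar
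resolution, and its sheafification computes (\ref{HH}).

We turn to the topological side. Let $\G$ be a finite group generated by $g$
and $h$. A {\it symplectic $\G$-bundle} is a smooth real or complex symplectic
vector bundle $E$ with a fiberwise symplectic action of $\G$. Locally it is a
product with a fixed symplectic representation. We set
\begin{equation}\label{F}
F(E)=\begin{cases}
E/(E^g+E^h) & \text{if $E$ is real,}\\
\big(E\otimes H^1(\Sigma,\cO_{\Sigma})\big)^{\G} & \text{if $E$ is complex.}
\end{cases}
\end{equation}
Here $\Sigma$ is the Galois $\G$-cover of $\CP^1$ with monodromies
$g,h,(gh)^{-1}$ at three points. Real bundles are oriented by an invariant
compatible complex structure on $E$; such structures form a contractible space.

Let $c_g$ be the codimension of $X^g$, which is a locally constant even number.
Consider the graded $G$-module
$$
H^{\bul}(X,G)=\bigoplus_{g\in G}H^{\bul-c_g}(X^g)\,.
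$$
For $\alpha\in H^{\bul}(X^g)$ and $\beta\in H^{\bul}(X^h)$ let
$i:Y=X^g\cap X^h\to X^{gh}$ be the inclusion and put
\begin{equation}\label{prod}
\alpha\cdot\beta=i_*\Big(\alpha|_Y\;\beta|_Y\;e\big(F(TX|_Y)\big)\Big)
\in H^{\bul}(X^{gh})\,.
\end{equation}
For real $X$ this is the {\it virtual product} of \cite{LUX}, \cite{GLSUX}. For
complex $X$ it is the product of Fantechi and G\"ottsche, and the ring of
invariants is the Chen-Ruan ring $H^{\bul}_{CR}([X/G],\bbK)$ \cite{FG}.

We can now state our results.

\begin{teo}\label{real}
For every equivariant quantization $\cA$ of a real symplectic manifold $X$
there is a $G$-equivariant isomorphism of graded $\bbK$-algebras
$$
HH^{\bul}(\cA,\cA\rtimes G)\cong H^{\bul}(X,G)\,,
$$
where the right hand side carries the virtual product.
\end{teo}

\begin{teo}\label{complex}
For every equivariant quantization $\cA$ of a complex symplectic manifold or a
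smooth symplectic variety $X$, the graded $\bbK$-algebra
$HH^{\bul}(\cA,\cA\rtimes G)$ is $G$-equivariantly isomorphic to $H^{\bul}(X,G)$
with the Fantechi-G\"ottsche product. In particular, there is an isomorphism of
graded algebras
$$
HH^{\bul}(\cA\rtimes G)\cong H^{\bul}_{CR}\big([X/G],\bbC((\h))\big)\,.
$$
\end{teo}

\begin{teo}\label{bracket}
Let $X$ be a compact real symplectic manifold or an affine symplectic variety.
Then the Gerstenhaber bracket on $HH^{\bul}(A\rtimes G)$ is zero. Moreover,
every deformation of $A\rtimes G$ over $\bbK[s]/(s^k)$, given by cochains of the
above kind, extends to $\bbK[[s]]$.
\end{teo}

{\bf Remark.} For trivial $G$ and compact $X$, theorems \ref{real} and
\ref{bracket} recover Theorem 1 of \cite{D}. The local cochains used there have
the same cohomology as the continuous ones, because modulo $\h$ both complexes
compute polyvector fields. If $G$ acts faithfully on a connected affine variety,
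then $A\rtimes G$ is Morita equivalent to $A^G$ \cite{DE}, so theorem
\ref{complex} also computes the ring $HH^{\bul}(A^G)$.

\section{Families of Weyl algebras and the cup product}
Until the proofs of the theorems, $X$ is a real or complex manifold and $\G$ is
a finite group generated by $g$ and $h$.

\subsection{Reminder of the quantum Darboux theorem}
Let $B$ be a smooth manifold of parameters. We consider functions on $B\times X$
which are smooth and, if $X$ is complex, holomorphic along $X$. The operators
defining $\cA$ act on such functions and define a sheaf of algebras $\cA_B$ on
$B\times X$. In the same way we get $\cA^e_B$ on $B\times X\times X$.

A symplectic vector space $V$ has the Moyal quantization $\W$. A symplectic
vector bundle $E\to B$ carries the sheaf $\W_E$ with the fiberwise Moyal product,
and $\W^e_E$ is the corresponding sheaf on $E\oplus E$. An {\it isomorphism of
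families} is a $C^{\infty}_B((\h))$-linear isomorphism of algebras given by a
diffeomorphism over $B$, fiberwise holomorphic in the complex case, composed with
a series $1+\h Q_1+\dots$ of fiberwise differential operators.

We need the following standard fact (cf.\ \cite{F}, \cite{GR}) with parameters.

\begin{pred}\label{darboux}
Let $f:B\to X^{\G}$ be smooth and $E=f^*TX$. There is a $\G$-equivariant
isomorphism of families from $\cA_B$ near the graph of $f$ to $\W_E$ on a
fiberwise convex neighborhood of the zero section. It takes the graph to the zero
section, with fiberwise differential equal to the identity there. Its germs over
finitely many points of $B$ can be prescribed.
\end{pred}
We call such an isomorphism a {\it family of charts}.

{\bf Proof.} A partition of unity on $B$ and averaging over $\G$ give an
equivariant fiberwise coordinate map to $E$, with identity differential, on a
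neighborhood of the graph. Moser's argument, applied in each fiber with the
radial homotopy operator, makes this map symplectic. After shrinking the
neighborhood, a partition of unity on $B$ and averaging also identify $\cA_B$
equivariantly with the sheaf of Laurent series of functions. All these choices
can be prescribed at finitely many points.

We now have two fiberwise star-products on a fiberwise convex set, one of which
is the Moyal product. Suppose they agree modulo $\h^k$. Their difference in order
$k$ is a Hochschild cocycle. It is uniquely the sum of a bivector field $\beta$
and the coboundary of an operator $Q$ containing only derivatives of order at
least two. Conjugation by $1\pm\h^kQ$ removes the coboundary. If $k=1$, then
$\beta=0$. If $k>1$, the Jacobi identity shows that the $2$-form corresponding to
$\beta$ is closed. The radial homotopy then gives a vector field $\xi$ such that
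conjugation by $\exp(\h^{k-1}\xi)$ removes $\beta$.

Every correction is canonical. Hence it is smooth in the parameters,
equivariant, and trivial on the fibers where no correction is needed. $\Box$

To take the topology of $B$ into account, we adjoin its vector fields to the
algebra. Let $\cD_B$ be the sheaf of smooth differential operators on $B$ and put
$$
\cR=\cA^e_B\otimes_{C^{\infty}_B}\cD_B\,,\qquad \cL_k=\cA_B\,k\quad(k\in\G)\,.
$$
The product in $\cR$ is determined by $[\xi,a]=\xi(a)$ for a vector field $\xi$
on $B$. Vector fields act on $\cL_k$ by differentiation, so $\cL_k$ is an
$\cR$-module.

\begin{pred}\label{gauge}
Let $\cU\subset B\times V$ be an invariant fiberwise convex neighborhood of the
zero section. Let $\Phi:\cA_B|_{\cU'}\to\W_B|_{\cU}$ be a $\G$-equivariant
isomorphism of families. Then $\Phi$ extends canonically to an isomorphism of the
algebras $\cR$ over $\cU'\times_B\cU'$ and $\cU\times_B\cU$. The extension is
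compatible with the modules $\cL_k$, with the twists by elements of $\G$, and
with composition of isomorphisms.
\end{pred}
{\bf Proof.} For a vector field $\xi$ on $B$ the operator $\Phi\xi\Phi^{-1}-\xi$
is a fiberwise derivation. Its leading term is a symplectic vector field, which
is Hamiltonian on the convex fibers. Subtracting the corresponding inner
derivation and iterating, we get
$$
\Phi\,\xi\,\Phi^{-1}=\xi+[\theta(\xi),\,\cdot\,]\,,\qquad \theta(\xi)\in\W_B(\cU)\,.
$$
The element $\theta(\xi)$ is unique up to a central one, that is, up to a series
of functions on $B$. If we require it to vanish on the zero section, then
$\theta$ is a $\G$-invariant $1$-form on $B$. We extend $\Phi$ by
\begin{equation}\label{theta}
\xi\mapsto\xi+\theta(\xi)\otimes1-1\otimes\theta(\xi)\,.
\end{equation}
The right hand side does not depend on the central ambiguity, which gives the
compatibility with composition. It has the required commutators with $\W^e_B$.
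Conjugation by $\Phi$ preserves brackets, so $d\theta+\frac12[\theta,\theta]$ is
central. Its two contributions to the curvature of (\ref{theta}) cancel, and so
(\ref{theta}) preserves brackets. Finally, invariance of $\theta$ gives
$\theta\,ak-ak\,\theta=[\theta,a]k$ and shows that (\ref{theta}) commutes with
the twists. $\Box$

Let $E$ be a symplectic $\G$-bundle. Applying proposition \ref{gauge} to its
transition functions, we obtain a sheaf of algebras $\cR_E\supset\W^e_E$ on
$E\oplus E$ and $\cR_E$-modules $\cL_k=\W_E\,k$.

\subsection{The structure class}
In each of the above situations we put
$$
\cH(k,k')=\RHom_{\cR}(\cL_k,\cL_{k'})\,.
$$
When $B$ is a point, $\cR=\cA^e$ and the hypercohomology of $\cH(1,g)$ is a
summand of (\ref{HH}). We identify the supports of these complexes with fixed
loci by means of the first projection.

Let $E=B\times V$, let $b^i$ be coordinates on $B$, and let $V^*$ be the space of
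complex valued linear functions on $V$. The elements of
\begin{equation}\label{Lambda}
\La_g=\{\,g(y)\otimes1-1\otimes y\;:\;y\in V^*\}\subset\W^e_B
\end{equation}
commute with each other and annihilate $g\in\cL_g$. Modulo $\h$, a basis of
$\La_g$ is a part of a coordinate system which cuts out the support of $\cL_g$.
Therefore the Koszul complex $\W^e_B\otimes\wedge^{\bul}\La_g$ is a free
resolution of $\cL_g$ over $\W^e_B$: on small convex sets it is exact modulo $\h$
by Hadamard's lemma, and exactness lifts order by order. Adding the commuting
elements $\pa/\pa b^i$ to $\La_g$, we get a Koszul resolution of $\cL_g$ over
$\cR_E$.

The space $V^*/(V^*)^g\cong(1-g)V^*$ is symplectic of dimension $c_g$. Let
$\nu_g$ be its Liouville form, viewed as an exterior form on $\La_1\cong V^*$.

\begin{pred}\label{local}
For $E=B\times V$ we have $\cH(1,g)\cong\bbK_{E^g}[-c_g]$. A generator is the
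class $\ve_g$ of the Koszul cochain $\nu_g\otimes g$. The forgetful map from
$\sExt^{c_g}_{\cR_E}(\cL_1,\cL_g)$ to $\sExt^{c_g}_{\W^e_E}(\cL_1,\cL_g)$ is
injective.
\end{pred}
{\bf Proof.} The complex $\cH(1,g)$ is the Koszul complex of the operators
$\pa/\pa b^i$ and
$$
T_ya=y*a-a*g(y)=(y-gy)\,a+\frac{\h}{2}\{y+gy,a\}\,,\qquad y\in V^*\,,
$$
on $\W_B$. Consider it before inverting $\h$, on a small product of convex sets.
Away from $E^g$ it is acyclic modulo $\h$. Near a point of $E^g$, take the
cochains which are divisible by $\nu_g$ and whose coefficients are constant along
$(1-g)V$. Since $T_y=\h\{y,\cdot\}$ for invariant $y$, they form a subcomplex
isomorphic to
\begin{equation}\label{DR}
\big(\Omega^{\bul-c_g}_{B\times V^g}[[\h]],\;d_B+\h\,d_{V^g}\big)\,.
\end{equation}
The functions $y-gy$ span the linear coordinates normal to $V^g$. So the
inclusion of (\ref{DR}) is a quasi-isomorphism modulo $\h$, and hence a
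quasi-isomorphism. Now invert $\h$ and apply the Poincar\'e lemma.

Over $\W^e_E$ the same computation holds without the forms on $B$. The forgetful
map is then the inclusion of $\bbK$ into Laurent series of functions on $B$.
$\Box$

We will compare different situations by the following device. Let $f:Z'\to Z$ be
a continuous map, let $\cR'$ and $\cR$ be sheaves of algebras on $Z'$ and $Z$,
and let $\cT$ be an $(\cR',f^{-1}\cR)$-bimodule. The functor
$\mathsf T=\cT\otimes^L_{f^{-1}\cR}f^{-1}(\cdot)$ induces morphisms
\begin{equation}\label{transfer}
f^{-1}\RHom_{\cR}(\cM,\cN)\to\RHom_{\cR'}(\mathsf T\cM,\mathsf T\cN)
\end{equation}
which commute with composition. We use four such functors.
\begin{enumerate}
\item[(T1)] For a smooth map $f:B'\to B$ and $E'=f^*E$, take
$\cT=\W^e_{E'}\otimes_{f^{-1}\W^e_E}f^{-1}\cR_E$. Vector fields on $B'$ act by
the chain rule, as for the inverse image of $\cD$-modules. The same definition
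applies to $\cA_B$. It commutes with the isomorphisms of proposition
\ref{gauge}, because $\theta$ pulls back as a $1$-form.
\item[(T2)] For bundles $E\to B$ and $E'\to B'$, take the external tensor product
over $\bbK$ and extend scalars to $\cR_{E\times E'}$.
\item[(T3)] For a real bundle $E$ with complexification $E_{\bbC}$, restrict to
$E\oplus E$ and extend scalars from $\cR_{E_{\bbC}}$ to $\cR_E$.
\item[(T4)] For the projection $p:B\times X\times X\to X\times X$, take
$\cT=\cA^e_B$.
\end{enumerate}
If we forget the vector fields, each of these functors is locally a derived
extension of scalars between algebras $\W^e$. It takes the Koszul resolutions
defined by (\ref{Lambda}) to Koszul resolutions, and the cochain
$\nu_g\otimes g$ to the cochain of the same name. For (T2) we use here that the
Liouville form of a direct sum is the product of the Liouville forms. By the
injectivity in proposition \ref{local},
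\begin{equation}\label{preserve}
\text{(T1)--(T4) take $\cL_k$ to $\cL_k$ and $\ve_k$ to $\ve_k$ for all $k\in\G$.}
\end{equation}
They also commute with the twists by elements of $\G$.

So far $\ve_g$, and with it (\ref{preserve}), refers to a choice of a local
trivialization or a chart.

\begin{pred}\label{canonical}
The generator $\ve_g$ depends neither on the local trivialization of $E$ nor on
the chart of $X$. Thus $\cH(1,g)$ is canonically isomorphic to
$\bbK_{E^g}[-c_g]$, respectively to $\bbK_{X^g}[-c_g]$. Every family of charts
identifies $p^*\ve_g$ with the generator of $f^*TX$.
\end{pred}
{\bf Proof.} By (T1), two generators can be compared over a single point of $B$.
There a change of trivialization is a linear symplectic map commuting with $g$,
and it preserves $\nu_g$. This settles the case of $E$.

Translations along $V^g$ also preserve $\ve_g$. So for $X$ it suffices to compare
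two $g$-equivariant charts centered at $x\in X^g$ with identity differential. By
(T4), the complex $\cH(1,g)$ for $\cA_B$ is the inverse image of that for $\cA$.
A family of charts for the group $\langle g\rangle$ therefore carries the
generator of $f^*TX$ to a section of the local system
$p^{-1}\sExt^{c_g}_{\cA^e}(\cA,\cA g)$. By (T1), its value over $b\in B$ is the
generator defined by the chart over $b$. Take $B=\mathbb R$ and $f\equiv x$, and
prescribe the two given charts over $0$ and $1$. The section is constant along
$\mathbb R$, so the two generators agree. The last assertion follows from the
same description of the section. $\Box$

Let $Y=X^{\G}$. The twist by $h$ gives $\cH(h,gh)\cong\bbK_{X^g}[-c_g]$. Hence
the composition $\cH(h,gh)\otimes\cH(1,h)\to\cH(1,gh)$ is a morphism
$$
\mu:\;\bbK_Y[-c_g-c_h]\to\bbK_{X^{gh}}[-c_{gh}]\,,
$$
that is, a class of degree $c_g+c_h-c_{gh}$ on $X^{gh}$ with support in $Y$.

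\begin{defi}
The structure class $\gamma(X)\in H^{\bul}(Y)$ is the class which corresponds to
$\mu$ under the Thom isomorphism. For a symplectic $\G$-bundle $E\to B$ the class
$\gamma(E)\in H^{\bul}(E^{\G})=H^{\bul}(B)$ is defined in the same way.
\end{defi}
All the shifts are even, so the cup product is given without signs by
\begin{equation}\label{cup}
\alpha\ve_g\cup\beta\ve_h=i_*\big(\alpha|_Y\,\beta|_Y\,\gamma(X)\big)\,\ve_{gh}\,.
\end{equation}
For a bundle, the restriction of $\mu$ to the zero section is
$$
\bar\mu(E)=\gamma(E)\,e(E^{gh}/E^{\G})\,,\qquad\text{and}\qquad
\ve_g\cup\ve_h=\bar\mu(E)\,\ve_{gh}\,.
$$

\begin{pred}\label{natural}
The structure classes have the following properties.
\begin{enumerate}
\item $\gamma(f^*E)=f^*\gamma(E)$ and $\gamma(E\oplus E')=\gamma(E)\gamma(E')$.
\item $\gamma(E)=1$ if $g$ or $h$ acts trivially on $E$.
\item $\bar\mu(E)=\bar\mu(E_{\bbC})$ for a real bundle $E$.
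\item $\gamma(X)=\gamma(TX|_Y)$.
\end{enumerate}
\end{pred}
{\bf Proof.} By (\ref{transfer}) and (\ref{preserve}), the functors (T1), (T3)
and (T4) pull $\mu$ back to $\mu$, and (T2) gives
$\mu(E\times E')=\mu(E)\times\mu(E')$. Thom classes are natural and
multiplicative, so we get part 1 by restricting to the diagonal of $B\times B$.
Part 3 follows by restricting to the zero section. Part 2 holds because the
generator of an element acting trivially is an identity morphism.

For part 4 take $B=Y$ and $f=\mathrm{id}$. By (T4) the structure class of $\cA_B$
is $1\times\gamma(X)\in H^{\bul}(B\times Y)$. By propositions \ref{darboux},
\ref{gauge} and \ref{canonical}, it agrees near the diagonal with the structure
class of $TX|_Y$. Restrict both to the diagonal. $\Box$

In particular, $\gamma(X)$ does not depend on the quantization.

\subsection{Computation of the structure class}
For a function $\phi$ on $\G$ we write $\delta\phi=\phi(g)+\phi(h)-\phi(gh)$.
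Let $t\in H^2(\CP^m)$ be the first Chern class of $\cO(1)$.

\begin{pred}\label{polar}
There is a constant $\kappa\in\bbK^{\times}$, independent of $\G$, with the
following property. Let $U_0$ be a complex representation of $\G$, let
$U=U_0\otimes\cO(1)$ on $B=\CP^m$, and let $E=U\oplus U^*$. Put
$$
l(k)=\dim U_0/U_0^k\,,\qquad \rho(k)=\kappa^{l(k)}\det\big(1-k\,|\,U_0/U_0^k\big)\,.
$$
Then
\begin{equation}\label{polar-eq}
\bar\mu(E)=\frac{\rho(gh)}{\rho(g)\rho(h)}\;t^{\,\delta l}\,.
\end{equation}
\end{pred}
{\bf Proof.} Add to $U$ the line bundle $(\det U)^{-1}$ with the trivial action of
$\G$. By proposition \ref{natural} this does not change $\bar\mu(E)$. Now $U$ has
rank $r=\dim U_0+1$, and its holomorphic transition functions have determinant
one. By naturality we may assume $m\ge2r$.

{\it Step 1: passage to $\cD$-modules.} Let $P$ be the total space of
$U\oplus U$ and $\cD_P$ the sheaf of holomorphic differential operators on it.
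Let $\pi:E\oplus E\to P$ be the projection. Choose local fiber coordinates $q^i$
on $U$ and $p_i$ on $U^*$ with $[p_i,q^j]=\h\,\delta_i^j$. The formulas
$$
q_1\mapsto q\otimes1,\quad q_2\mapsto1\otimes q,\quad
\frac{\pa}{\pa q_1}\mapsto\frac{p\otimes1}{\h},\quad
\frac{\pa}{\pa q_2}\mapsto-\frac{1\otimes p}{\h},\quad
\frac{\pa}{\pa b}\mapsto\frac{\pa}{\pa b}
$$
define locally a homomorphism $\pi^{-1}\cD_P\to\cR_E$, where $b$ now stands for
holomorphic coordinates. A change of trivialization adds to $\pa/\pa b$ in
$\cD_P$ a vector field $a^i_j(q_1^j\,\pa/\pa q_1^i+q_2^j\,\pa/\pa q_2^i)$. In
$\cR_E$ it adds $\theta\otimes1-1\otimes\theta$ with
$\theta=\h^{-1}a^i_j\,q^j*p_i$. (We sum over $i$ and $j$.) The two differ by the
trace of $a$, which is zero. So the homomorphism is global. The antiholomorphic
derivatives commute with its image, and $\theta$ vanishes on them. Hence
$$
\cT=\cR_E\Big/\sum_i\cR_E\,\frac{\pa}{\pa\bar b^i}
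$$
is a globally defined $(\cR_E,\pi^{-1}\cD_P)$-bimodule.

Let $P_k=\{q_1=kq_2\}\subset P$ and let $\cM_k=\cH^r_{[P_k]}(\cO_P)$ be the
$\cD_P$-module of delta functions on $P_k$. Since the transition functions have
determinant one, it has the global generator $\delta(q_1-kq_2)$. Locally $\cM_k$
has a Koszul resolution on the commuting operators $\pa/\pa b^i$, the linear
equations of $P_k$, and the constant fiberwise vector fields tangent to $P_k$. Up
to factors of $\h$, the last two groups map to a basis of $\La_k$. Therefore the
functor $\mathsf T$ defined by $\cT$ takes $\cM_k$ to $\cL_k$. It intertwines the
substitution $q_2\mapsto hq_2$ with the twist by $h$.

{\it Step 2: composition of Thom classes.} We use the Riemann-Hilbert
correspondence \cite{K} in the following form. For regular holonomic modules the
De Rham functor induces an isomorphism of $\RHom$ complexes, and it takes
$\cM_k$ canonically to $\bbC_{P_k}[m+r]$. The submanifolds $P_k$ and $P_{k'}$
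intersect cleanly. So $\RHom_{\cD_P}(\cM_k,\cM_{k'})$ is a shift of the constant
sheaf on $P_k\cap P_{k'}$, generated by the Thom class of this intersection in
$P_{k'}$.

Let $\tau_k:\cM_1\to\cM_k[2l(k)]$ be this generator. We use the same symbol for
its translates under $q_2\mapsto hq_2$. The corresponding morphism of constant
sheaves restricts on the zero section of $P$ to $e(U/U^k)=t^{l(k)}$. We have
$\tau_g\circ\tau_h=x\,\tau_{gh}$ for some $x\in H^{\bul}(B,\bbC)$. Restriction to
the zero section gives $t^{l(g)+l(h)}=x\,t^{l(gh)}$. Since $m\ge2r$,
\begin{equation}\label{tau}
\tau_g\circ\tau_h=t^{\,\delta l}\,\tau_{gh}\,.
\end{equation}

{\it Step 3: comparison of generators.} Fix $k\in\G$ and put $l=l(k)$. Locally
write $q=(x,z)$, where $x$ and $z$ are coordinates on $U^k$ and $(1-k)U$. Put
$u=z_1-z_2$ and $v=z_1-kz_2$. Then $(b,x_1,x_2,u,v)$ are coordinates on $P$. The
generators of $\cM_1$ and $\cM_k$ are $\delta(x_1-x_2,u)$ and
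$\delta(x_1-x_2,v)$. Resolve $\cM_1$ by the Koszul complex on
$$
\pa_b\,,\quad x_1-x_2\,,\quad \pa_{x_1}+\pa_{x_2}\,,\quad u\,,\quad \pa_v\,.
$$
Let $\psi$ be the cocycle which takes
$u^1\wedge\dots\wedge u^l\wedge\pa_{v^1}\wedge\dots\wedge\pa_{v^l}$ to the
generator of $\cM_k$ and the other monomials to zero. The vector fields
$\pa_{z_1}+\pa_{z_2}$ are obtained from the $\pa_v$ by the matrix $1-k$. Hence
$$
\mathsf T\psi=\pm\,\h^l\det\big(1-k\,|\,U_0/U_0^k\big)\,\ve_k\,,
$$
with a sign depending only on $l$. In particular the class of $\psi$ is nonzero.
In the chosen coordinates the two modules, $\psi$ and $\tau_k$ do not involve
$k$. So $\tau_k$ is a nonzero multiple of $\psi$, with a coefficient depending
only on $m$, $r$ and $l$. Thus
$$
\mathsf T\tau_k=\kappa_l\,\det\big(1-k\,|\,U_0/U_0^k\big)\,\ve_k\,,\qquad
\kappa_l=\kappa_l(m,r)\in\bbK^{\times}\,.
$$
Applying $\mathsf T$ to (\ref{tau}), we get (\ref{polar-eq}) with $\kappa_l$ in
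place of $\kappa^l$.

{\it Step 4: the constants.} Let $g$ and $h$ be diagonal matrices with entries
$\pm1$ and with disjoint sets of entries $-1$. Then $E^{gh}=E^{\G}$, and
$\gamma(E)=1$ by parts 1 and 2 of proposition \ref{natural}. This gives
$\kappa_{l+l'}=\kappa_l\kappa_{l'}$ for $l+l'\le\dim U_0$, so
$\kappa_l=\kappa_1^l$. Next let $g=h=\mathrm{diag}(\zeta,1,\dots,1)$, where
$\zeta$ is a primitive cube root of unity. Then
$$
\bar\mu(E)=\kappa_1^{-1}(1-\zeta^2)(1-\zeta)^{-2}\,t\,.
$$
By proposition \ref{natural}, the restriction of the left hand side to $\CP^1$
depends neither on $m$ nor on $r$. The same is then true of $\kappa=\kappa_1$.
$\Box$

For a symplectic $\G$-bundle $E$ and $k\in\G$ we now put
\begin{equation}\label{lambda}
\la_k=\begin{cases}
\kappa^{c_k/2}\,\det_{\bbC}\big(1-k\,|\,E/E^k\big) & \text{if $E$ is real,}\\
(\sqrt{-1}\,\kappa)^{c_k/2}\,\det\big(1-k\,|\,E/E^k\big)^{1/2} &
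\text{if $E$ is complex.}
\end{cases}
\end{equation}
The first determinant is taken for an invariant compatible complex structure and
does not depend on its choice. The second is a positive number, because the
eigenvalues come in conjugate pairs, and we take its positive square root. The
factors $\la_k$ are locally constant and multiplicative in $E$.

\begin{pred}\label{main}
For every real or complex symplectic $\G$-bundle $E$, the class
$\tilde\gamma(E)=\la_g\la_h\la_{gh}^{-1}\,\gamma(E)$ is equal to $e(F(E))$.
\end{pred}
{\bf Proof.} Both classes are natural and multiplicative. We first treat three
special cases.

(a) Let $E=U\oplus U^*$ be as in proposition \ref{polar}. If $k$ has eigenvalues
$\exp(2\pi\sqrt{-1}\,\alpha_j)$ on a complex representation, with
$0\le\alpha_j<1$, its age is $\sum\alpha_j$. Let $a(k)$ and $a^*(k)$ be the ages
on $U_0$ and $U_0^*$, so that $a+a^*=l$. The rank formula \cite[Lemma 1.12]{FG}
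says that
$$
\dim\big(U_0\otimes H^1(\Sigma,\cO_{\Sigma})\big)^{\G}+\dim U_0^{gh}/U_0^{\G}=\delta a\,,
$$
and likewise for $U_0^*$. Therefore
\begin{equation}\label{ages}
e(F(E))\,e(E^{gh}/E^{\G})=t^{\,\delta a}(-t)^{\delta a^*}
=(-1)^{\delta a^*}t^{\,\delta l}\,.
\end{equation}
On the other hand, the identity
$1-e^{-2\pi\sqrt{-1}\alpha}=2\sqrt{-1}\,\sin(\pi\alpha)\,e^{-\pi\sqrt{-1}\alpha}$
gives $\rho(k)=\la_k\,e^{-\pi\sqrt{-1}\,a^*(k)}$. By (\ref{polar-eq}), the class
$\tilde\gamma(E)\,e(E^{gh}/E^{\G})$ is also equal to (\ref{ages}). The factor
$e(E^{gh}/E^{\G})$ is a power of $t$ up to sign, and it can be cancelled when $m$
is large. Smaller $m$ follow by restriction.

(b) Let $E$ be the real symplectic bundle underlying $U=U_0\otimes\cO(1)$, with
an invariant Hermitian metric. Then $E_{\bbC}=U\oplus U^*$ and $\la_k=\rho(k)$.
Propositions \ref{natural} and \ref{polar} give
$\tilde\gamma(E)\,e(E^{gh}/E^{\G})=t^{\,\delta l}$. We also have
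$$
\dim U_0/(U_0^g+U_0^h)+\dim U_0^{gh}/U_0^{\G}=\delta l\,.
$$
So we conclude by cancelling as in (a).

(c) Let $E=V$ be a complex symplectic representation and $B$ a point. The age of
$k$ on $V$ is $c_k/2$, so the rank formula shows that $\tilde\gamma(V)$ has degree
$2\dim F(V)$. If $F(V)\ne0$, both classes vanish. Suppose $F(V)=0$. The space
$V\oplus V$ is the sum of the invariant Lagrangian subspaces
$\{(v,\pm\sqrt{-1}\,v)\}$. Hence $\tilde\gamma(V)^2=1$ by (a) with $m=0$. By
proposition \ref{sign} in Appendix B the number $\tilde\gamma(V)$ is positive.
Thus it equals $1=e(F(V))$.

Now let $E$ be arbitrary, with fiber $V$ and connected base. Its structure group
$Sp(V)^{\G}$ reduces to a maximal compact subgroup $Z$. Let $T\subset Z$ be a
maximal torus. On the associated bundle $B'\to B$ with fiber $Z/T$ the structure
group reduces to $T$. The fiber is compact with nonzero Euler characteristic, so
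$H^{\bul}(B)\to H^{\bul}(B')$ is injective. We may therefore assume that the
structure group is $T$.

Decompose $V$ into weight spaces $V_{\chi}$, which are $\G$-stable, and let
$L_{\chi}$ be the line bundle associated with the weight $\chi$. Each $L_{\chi}$
is a pullback of $\cO(1)$. If $E$ is real, then $Z$ is the centralizer of $\G$ in
a unitary group and $E=\bigoplus V_{\chi}\otimes L_{\chi}$ is a sum of pullbacks
of bundles of type (b). If $E$ is complex, then $V_{\chi}$ and $V_{-\chi}$ are
isotropic and dual to each other for $\chi\neq0$. So $E$ is a sum of pullbacks of
bundles of type (a) and of the constant bundle with fiber $V_0$, which is covered
by (c). $\Box$

~\\
{\bf Proofs of theorems \ref{real} and \ref{complex}.} Let $X$ be a real or
complex manifold, and define $\la_g$ on $X^g$ by applying (\ref{lambda}) to
$TX|_{X^g}$. By proposition \ref{canonical} the map
$$
H^{\bul}(X,G)\to HH^{\bul}(\cA,\cA\rtimes G)\,,\qquad
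H^{\bul}(X^g)\ni\alpha\mapsto\alpha\,\la_g\,\ve_g
$$
is an isomorphism of graded vector spaces. It is $G$-equivariant because $\la_g$
and $\ve_g$ are canonical. Formula (\ref{cup}), part 4 of proposition
\ref{natural} and proposition \ref{main} show that it takes the product
(\ref{prod}) to the cup product. The algebraic case follows from the analytic one
by proposition \ref{gaga} in Appendix A. $\Box$

~\\
{\bf Proof of theorem \ref{bracket}.} Let $\dim X=2n$, $A_+=\cA_+(X)$,
$\bbB=A\rtimes G$ and $\bbB^{cl}=\cO(X)\rtimes G$. We use normalized Hochschild
chains and cochains of $\bbB^{cl}$, with projective tensor products in the real
case, and series in $\h$ with such coefficients. By theorems \ref{real} and
\ref{complex}, $HH^{\bul}(\bbB)$ has the finite dimension
$d=\dim H^{\bul}(X,G)^G$. We need four known facts.
\begin{enumerate}
\item[(i)] The cap product with the class of $\omega^n$ is an isomorphism
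$HH^j(\bbB^{cl})\to HH_{2n-j}(\bbB^{cl})$ for all $j$. This is the self-duality
of the local Koszul resolution of the diagonal, followed by taking
$G$-invariants (cf.\ \cite{DE}). The periodic cyclic homology of $\bbB^{cl}$ has
total dimension $d$ \cite{BN}, \cite{Ba}.
\item[(ii)] $HH_{2n}(A)\cong H^0(X)$ \cite[Theorem A2.1]{NT}, \cite{DE}.
\item[(iii)] Let a product $\mathsf m$ on $\bbB^{cl}[[\h]][s]/(s^k)$ be congruent
to the classical one modulo $\h$. Then its $\h$-adically completed periodic
cyclic complex is isomorphic to that of the classical product. The isomorphism
is the parallel transport of Getzler's connection \cite{Ge} along the family
obtained from $\mathsf m$ by $\h\mapsto w\h$, $0\le w\le1$. It converges
$\h$-adically.
\item[(iv)] On Hochschild homology one has
$\iota_{[\alpha,\beta]}=\pm[[\mathsf B,\iota_{\alpha}],\iota_{\beta}]$, where
$\iota$ is the cap product and $\mathsf B$ is Connes' operator \cite{DGT}.
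\end{enumerate}
The last two facts are proved by explicit formulas on chains, which apply to our
completed complexes.

We first lift the duality (i). Since $HH_{2n+1}(\cO(X))=0$, the module
$HH_{2n}(A_+)$ is torsion free, and hence complete, being the homology of a
complete complex. Its reduction modulo $\h$ embeds into the kernel of
Brylinski's differential \cite{Br} on $2n$-forms. This kernel consists of the
locally constant multiples of $\omega^n$. By (ii) the embedding is onto. So
$\omega^n$ lifts to a class $\eta\in HH_{2n}(A_+)$, which we average over $G$ and
map to $HH_{2n}(A_+\rtimes G)$. The cap product with $\eta$ is a
quasi-isomorphism modulo $\h$, and therefore
\begin{equation}\label{duality}
\cap\,\eta:\;HH^j(\bbB)\xrightarrow{\ \sim\ }HH_{2n-j}(\bbB)\,.
\end{equation}

Let $\bbB_k$ be a deformation of $\bbB$ over $\bbK[s]/(s^k)$ with product
$\mathsf m$. After multiplying $s$ by a power of $\h$, we may assume that
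$\mathsf m$ is as in (iii). Hochschild homology vanishes above degree $2n$
already before inverting $\h$. So cyclic and periodic cyclic homology agree in
large degrees $N$. Inverting $\h$ and using (i) and (iii), we get
\begin{align*}
kd&=\dim_{\bbK}\big(HC_N(\bbB_k)\oplus HC_{N+1}(\bbB_k)\big)\\
&\le\dim_{\bbK}HH_{\bul}(\bbB_k)\le k\dim_{\bbK}HH_{\bul}(\bbB)=kd\,.
\end{align*}
The first inequality comes from the spectral sequence from Hochschild to cyclic
homology, and the second from the filtration by powers of $s$. Both must be
equalities.

For $k=1$ this shows that $\mathsf B=0$ on $HH_{\bul}(\bbB)$. By (iv) we get
$\iota_{[\alpha,\beta]}\eta=0$, and $[\alpha,\beta]=0$ by (\ref{duality}).

For general $k$ put $\bbB_{k-1}=\bbB_k/(s^{k-1})$. The dimension count and the
long exact sequence show that $HH_{\bul}(\bbB_k)\to HH_{\bul}(\bbB_{k-1})$ is
onto. By induction $\eta$ lifts to $\bbB_k$. The cap product with the lift is a
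quasi-isomorphism, because it is one modulo $s$. Hence
$\dim HH^{\bul}(\bbB_k)=kd$, and likewise for $k-1$. It follows that the
connecting map $HH^2(\bbB_{k-1})\to HH^3(\bbB)$ is zero.

Regard $\mathsf m$ as a polynomial in $s$ of degree less than $k$. The
obstruction to extending it by one order is the class of the cocycle $o$ defined
by $\frac12[\mathsf m,\mathsf m]=s^ko$ mod $s^{k+1}$. Differentiating, we get
$[\mathsf m,\pa_s\mathsf m]=ks^{k-1}o$ mod $s^k$. So, up to sign, $ko$ is the
image of $\pa_s\mathsf m$ under the connecting map. Thus the obstruction
vanishes at every order. $\Box$

\section{Concluding remarks}
We end with an example, an application, and the limits of the results.

First, the Euler classes in theorem \ref{real} change the isomorphism class of
the ring. Let $G=\{1,g\}$ interchange the factors of $X=S^2\times S^2$. Let
$x_1,x_2$ be the positive generators of the second cohomology of the factors,
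$x=x_1+x_2$, and let $\sigma$ be the unit class of the diagonal $X^g$. The ring
of invariants has the basis $x,\sigma$ in degree two and $x^2,x\sigma$ in degree
four. For the pair $(g,g)$ the bundle (\ref{F}) is $TS^2$, so
$\sigma^2=2x_1x_2=x^2$. Therefore
$$
(\alpha x+\beta\sigma)^2=(\alpha^2+\beta^2)\,x^2+2\alpha\beta\,x\sigma\,,
$$
and no nonzero element of degree two has square zero. The formula of Theorems VI
and VII of \cite{PPTT} (we refer to the arXiv version) gives $\sigma^2=0$. In
general that formula keeps the terms of (\ref{prod}) with $c_g+c_h=c_{gh}$. They
form the associated graded product for the filtration by cohomological degree on
the fixed loci.

Second, let $S$ be a projective K3 or abelian surface. By \cite{FG} the
Chen-Ruan ring of $[S^N/\mathfrak S_N]$ becomes the cohomology ring of the
Hilbert scheme $S^{[N]}$ after a change of signs. Over $\bbC$ this change is
achieved by rescaling the sector of $g$ by $(\sqrt{-1})^{c_g/2}$. Theorem
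\ref{complex} gives the following.
\begin{cor}
For every $\mathfrak S_N$-equivariant quantization $\cA$ of $S^N$, the graded
algebras $HH^{\bul}(\cA\rtimes\mathfrak S_N)$ and $H^{\bul}(S^{[N]},\bbC((\h)))$
are isomorphic. $\Box$
\end{cor}

Third, by theorem \ref{bracket} every vector of $HH^2(A\rtimes G)$ is tangent to
a formal curve in the base of the versal deformation. The lowest order term of
any equation of this base would then vanish identically. So the base is the
whole formal neighborhood of zero in $H^2(X,G)^G$.

Finally, we have treated only global quotients, and theorems \ref{real} and
\ref{complex} concern cohomology rings. We do not construct a differential graded
model of the kind given in \cite[Theorem 2]{D} for the trivial group.

\appendix
\section{Appendix. Algebraic and analytic quantizations}
Let $X$ be a smooth symplectic variety. The operators which define an equivariant
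quantization $\cA$ also define an equivariant quantization $\cA^{an}$ of the
associated complex manifold. Locally $\cA_+g$ has a finite free resolution over
$\cA^e_+$, lifted from one modulo $\h$. It follows that derived extension of
scalars takes $\cA_+g$ to $\cA^{an}_+g$. By (\ref{transfer}) we get a
$G$-equivariant homomorphism of rings
\begin{equation}\label{an}
HH^{\bul}(\cA,\cA\rtimes G)\to HH^{\bul}(\cA^{an},\cA^{an}\rtimes G)\,.
\end{equation}

\begin{pred}\label{gaga}
The map (\ref{an}) is bijective.
\end{pred}
{\bf Proof.} Fix $g$. The summands in question are the hypercohomology of
complexes supported on $X^g$. This set is covered by finitely many $g$-stable
affine open subsets of $X$, and their intersections are affine. By the
Mayer-Vietoris sequence we may assume that $X$ is affine.

Let $Q=R\mathrm{Hom}_{\cA^e_+}(\cA_+,\cA_+g)$, and define $Q^{an}$ in the same
way. The two summands are the cohomology of $Q[\h^{-1}]$ and $Q^{an}[\h^{-1}]$.
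For $Q$ this holds because $X\times X$ is Noetherian. For $Q^{an}$ we use
(\ref{DR}) with $B$ a point. It shows that the local cohomology sheaves are the
constant sheaf $\bbC[[\h]]$ on $X^g$ and finitely many sheaves annihilated by
$\h$. Since $X^g$ has the homotopy type of a finite complex, inverting $\h$
commutes with hypercohomology.

Both $Q$ and $Q^{an}$ are derived $\h$-adically complete, since $\cA_+g$ is the
derived limit of its quotients by powers of $\h$. So $Q\to Q^{an}$ can be
represented by a map of complexes of complete torsion free modules. Filter their
localizations by powers of $\h$. In each filtration degree the first page of the
spectral sequence is
$$
\Ext^{\bul}_{\cO_{X\times X}}(\cO_X,\cO_Xg)=
H^0\big(X^g,\wedge^{\bul-c_g}TX^g\otimes\det N\big)\cong\Omega^{\bul-c_g}(X^g)\,,
$$
with algebraic or holomorphic sections respectively. Here $N$ is the normal
bundle of $X^g$. We use the standard description of the local Ext sheaves
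\cite[Theorem 1.1]{NS}, the vanishing of higher coherent cohomology on affine and
Stein spaces, and the identifications given by $\omega$ and $\nu_g$.

By (\ref{DR}) the first differential is the De Rham differential, up to sign, in
the holomorphic case. The same holds in the algebraic case, because algebraic
forms embed into holomorphic ones. By Grothendieck's theorem \cite{Gr} the two De
Rham complexes have the same cohomology, so our map is an isomorphism on the
second pages. Both filtrations are complete and exhaustive. The Eilenberg-Moore
comparison theorem \cite[Theorem 5.5.11]{We} then says that the map is a
quasi-isomorphism. $\Box$

\section{Appendix. Quaternionic triples of Lagrangian subspaces}
The following statement was used in case (c) of the proof of proposition
\ref{main}. Its proof relies only on case (a).

\begin{pred}\label{sign}
Let $V$ be a complex symplectic representation of $\G$ with $F(V)=0$. Then
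$\tilde\gamma(V)$ is a positive real number.
\end{pred}
{\bf Proof.} By proposition \ref{natural} we may assume $V^{\G}=0$. The rank
formula then turns the condition $F(V)=0$ into
\begin{equation}\label{dims}
\dim V^g+\dim V^h+\dim V^{gh}=\dim V\,.
\end{equation}
Let $V'$ be the orthogonal sum of three symplectic spaces of these dimensions,
with $(g,h)$ acting on them as $(1,-1)$, $(-1,1)$ and $(-1,-1)$. This is a
representation of $\mathbb Z_2\times\mathbb Z_2$ with $F(V')=0$ and with the same
dimensions of fixed spaces as $V$. It has an invariant Lagrangian splitting, so
$\tilde\gamma(V')=1$ by case (a). We compare $V$ with $V'$.

A finite subgroup of a complex symplectic group lies in a compact symplectic
group. So there is a $\G$-invariant antilinear operator $j$ on $V^*$ with
$$
j^2=-1\,,\qquad\{jy,jy'\}=\overline{\{y,y'\}}\,,\qquad
\{y,jy\}>0\ \text{ for }y\neq0\,.
$$
It acts on the symplectic space $S=V^*\oplus V^*$ of linear elements of $\W^e$.
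It preserves the Lagrangian subspaces $L_1=\La_1$, $L_2=\La_h$ and
$L_3=\La_{gh}$. Put $L_{ab}=L_a\cap L_b$. The triple intersection is zero, and by
(\ref{dims}) the dimensions of the $L_{ab}$ add up to $\frac12\dim S$.

We claim that these dimensions determine $(S,j,L_1,L_2,L_3)$ up to symplectic
isomorphism. The pairing of $L_{12}$ with $L_3$ has no kernel in $L_{12}$. Choose
a $j$-stable complement $M$ to $L_3\cap L_{12}^{\perp}$ in $L_3$. Then
$S_{12}=L_{12}\oplus M$ is symplectic and $j$-stable. The spaces $L_1,L_2,L_3$
meet it in its Lagrangian subspaces $L_{12},L_{12},M$. Consequently each $L_a$ is
the sum of its intersections with $S_{12}$ and $S_{12}^{\perp}$, and $L_{23}$ and
$L_{13}$ lie in $S_{12}^{\perp}$. Repeating the argument twice and counting
dimensions, we get $S=S_{12}\oplus S_{23}\oplus S_{13}$. Each summand is
$L_{ab}\oplus L_{ab}^*$, and the action of $j$ on $L_{ab}$ determines its action
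on $L_{ab}^*$. Quaternionic vector spaces of equal dimension are isomorphic, so
the claim follows.

Thus there is a symplectic isomorphism $S\to S'$ which commutes with $j$ and
takes the triple of $V$ to the triple of $V'$. The sheaf $\W^e$ is the Moyal
quantization of $S^*$, and $\cL_k=\W^e/\W^e\La_k$. So this isomorphism identifies
the three modules, their Koszul resolutions and the composition maps. Being
complex linear, it also preserves Thom classes.

It remains to compare the generators. Each is given by a volume form on one of
the quaternionic spaces $L_a/L_{ab}$. Call a volume form positive if it is
positive on the bases $y_1,jy_1,y_2,jy_2,\dots$. This does not depend on the
basis, because an invertible quaternionic linear map has positive complex
determinant. The Liouville forms $\nu_k$ are positive, as one sees on an
orthonormal basis, and the twist by $h$ commutes with $j$. Hence the three
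generators for $V$ go to positive multiples of those for $V'$. The factors
(\ref{lambda}) for $V$ and $V'$ also differ by positive numbers. Therefore
$\tilde\gamma(V)$ is a positive multiple of $\tilde\gamma(V')=1$. $\Box$

\end{document}
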